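\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[margin=1.3in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\Cay}{{\sf Cay}}
\newcommand{\T}{\intercal}

\begin{document}
\title{Storage codes on triangle-free graphs with nearly optimal redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a storage code on a graph, the symbol held by each vertex is determined by the symbols of its neighbors. On a triangle-free graph with $N$ vertices, every such code has redundancy $\Omega(\sqrt{N\log N})$, while the best known constructions have redundancy of order $N^{3/4}$. We construct explicit triangle-free graphs with linear storage codes of redundancy $N^{1/2+o(1)}$ over every alphabet. Thus the largest possible rate is $1-N^{-1/2+o(1)}$.

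On triangle-free coset graphs of binary codes we attain redundancy $3N^{2/3}$, which is the optimal order for full-parity codes in odd characteristic. We also show that binary codes of rate approaching one exist on graphs of arbitrarily large girth.

As a consequence we obtain a constructive bound $R(3,t)\ge t^{2-o(1)}$ on Ramsey numbers.
\end{abstract}
\maketitle

\section{Introduction}
Let $G(V,E)$ be an undirected graph with $N$ vertices and let $Q$ be an alphabet of size $q$. A set $\cC\subset Q^V$ is a {\em storage code} on $G$ if, for every vertex $v$, any two codewords that agree on the neighbors of $v$ also agree on $v$. Its {\em rate} is $\frac1N\log_q|\cC|$ and its {\em redundancy} is $N-\log_q|\cC|$. We write $R_q(G)$ for the largest rate of a $q$-ary storage code on $G$. These codes were introduced by Mazumdar \cite{Maz} and by Shanmugam and Dimakis \cite{SD} to model local repair in distributed storage. They are closely tied to index codes and to guessing games on graphs \cite{Riis}.

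\begin{example}\label{ex:clebsch}
The Clebsch graph has vertex set $\F_2^4$, and two vertices are adjacent if they differ in one coordinate or in all four. It has no triangles. Requiring each bit to equal the sum of the five neighboring bits defines a storage code of length $16$ and dimension $10$ \cite{CDR}.
\end{example}

A clique needs only one redundant symbol, so high rate is easy to reach on graphs covered by large cliques. For triangle-free graphs it was once conjectured that the rate cannot exceed $1/2$ \cite{CM}, and Example~\ref{ex:clebsch} refutes this. Barg and Z\'emor \cite{BZ} constructed triangle-free coset graphs with binary codes of rate approaching $3/4$, and asked how large the rate can be. It is now known that it can approach $1$, so the question is how fast. The smallest redundancy obtained so far is of order $N^{3/4}$, and the lower bound is of order $\sqrt{N\log N}$. The earlier results are reviewed in the next section.

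Our main result, Theorem~\ref{thm:main}, determines the exponent. For every large $N$ we give an explicit triangle-free graph with a storage code of redundancy at most
\[
\sqrt N\cdot 2^{O(\sqrt{\log N\log\log N})}
\]
over every alphabet. This meets the lower bound up to a factor $N^{o(1)}$, which we do not know how to remove.

We then have two further results. In the setting of \cite{BZ}, that of binary full-parity codes on coset graphs, we lower the redundancy from about $N^{0.847}$ to $3N^{2/3}$. We show that in odd characteristic, full-parity codes on triangle-free abelian Cayley graphs cannot have redundancy of smaller order. We also prove that the binary rate can approach $1$ when all short cycles are forbidden, even as well as odd.

The paper is organized as follows. Section~\ref{sec:background} collects known bounds and constructions. Section~\ref{sec:cancel} proves the rank estimate on which our codes are based. Section~\ref{sec:coset} applies it to coset graphs, and Section~\ref{sec:main} contains the main construction. Section~\ref{sec:girth} treats graphs of large girth. Section~\ref{sec:discussion} gives some consequences and lists open problems.

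\section{Background}\label{sec:background}

\subsection{Storage codes and matrix rank}
Let $A=A(G)$ be the adjacency matrix of $G$. The kernels of $I-A$ and of $I+A$ in $\Z_q^N$, or in $\F_q^N$, are storage codes, since in either of them a symbol equals the sum of the neighboring symbols up to sign. Following \cite{BZ}, we call them {\em full-parity} codes. For $q=2$ they coincide.

Unless a field is specified, $\rk M$ is the rank of an integer matrix $M$ over $\mathbb Q$. It is an upper bound on the rank of $M$ over every field. By the Smith normal form, the kernel of an $N\times N$ integer matrix $M$ in $\Z_q^N$ has at least $q^{N-\rk M}$ elements. Therefore
\begin{equation}\label{eq:rank}
R_q(G)\ge 1-\frac1N\rk(I\pm A)\qquad\text{for all }q\ge2 .
\end{equation}
Logarithms are to base $2$, and $[L]=\{1,\dots,L\}$.

\subsection{Bounds for storage codes}
The symbols on an independent set are determined by the other symbols. Hence \cite{CM,Maz}
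\begin{equation}\label{eq:alpha}
R_q(G)\le 1-\alpha(G)/N,
\end{equation}
where $\alpha(G)$ is the independence number. By results of Ajtai, Koml\'os, and Szemer\'edi \cite{AKS} and Shearer \cite{Sh}, there is an absolute constant $c_0>0$ such that every triangle-free graph on $N$ vertices satisfies
\begin{equation}\label{eq:shearer}
\alpha(G)\ge c_0\sqrt{N\log N},\qquad\text{and}\qquad \alpha(G)\ge c_0N\frac{\log n}{n}\quad\text{if $G$ is $n$-regular, $n\ge2$}.
\end{equation}

\subsection{Constructions of storage codes}
Golovnev and Haviv \cite{GH} bounded the minrank of generalized Kneser graphs. Their result yields redundancy $O(N^{0.92})$ on triangle-free graphs, and rate approaching $1$ on graphs without short {\em odd} cycles.

For binary full-parity codes on coset graphs, rate approaching $1$ was obtained by Barg, Schwartz, and Yohananov \cite{BSY} and by Huang and Xiang \cite{HX}. Deng, Huang, Weng, and Xiang \cite{DHWX} proved the same for the BCH family proposed in \cite{BZ}. Zabokritskiy \cite{Z} showed that the redundancy of that family has order $N^{\log_4(1+\sqrt5)}\approx N^{0.847}$.

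The best exponent comes from incidence graphs. Codenotti, Pudl\'ak, and Resta \cite{CPR} found directed graphs without transitive triangles for which $\rk(A-I)=O(N^{2/3})$. Their method also gives undirected triangle-free graphs with $\rk(A-2I)=O(N^{3/4})$; see \cite[Appendix A]{BLS}. Recently Lu, Wu, and Zhou \cite{LWZ} constructed triangle-free graphs with $\rk(I+A)=O(N^{3/4})$, answering a question of Beniamini, Linial, and Shraibman \cite{BLS}.

\section{Cancelling cliques}\label{sec:cancel}
A disjoint union of large cliques gives a matrix of small rank with a unit diagonal. We will cancel its off-diagonal entries with a second matrix of small rank, at the price of creating new edges between different cliques. Decompositions of this general type appear in \cite{CPR,BSY,LWZ}. Our version splits each clique into complete bipartite graphs along a binary tree, and cancels pieces of many different cliques with one large complete bipartite graph.

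Let $\Omega$ be a finite set and let $V=\Omega\times\{0,1\}^L$. We write vertices as $(c,x)$ and put $x_{<i}=(x_1,\dots,x_{i-1})$. For a map $g$ defined on $V$ and for $i\in[L]$, let $B(g,i)$ be the $V\times V$ zero-one matrix whose entry at $((c,x),(c',y))$ is $1$ exactly when
\[
g(c,x)=g(c',y)\quad\text{and}\quad x_i\ne y_i .
\]
Each value of $g$ contributes the adjacency matrix of one complete bipartite graph, so
\begin{equation}\label{eq:B}
\rk B(g,i)\le 2|g(V)| .
\end{equation}

\begin{lemma}\label{lem:cancel}
Let $g_1,\dots,g_L$ be maps on $V$ such that, for all $c,x,y$ and $i$,
\begin{equation}\label{eq:prefix}
g_i(c,x)=g_i(c,y)\iff x_{<i}=y_{<i}.
\end{equation}
Let $E_i$ be the set of pairs $\{(c,x),(c',y)\}$ with $c\ne c'$ at which $B(g_i,i)$ equals $1$. If the sets $E_i$ are pairwise disjoint, then the graph $G$ with edge set $\bigcup_iE_i$ satisfies
\[
\rk(I-A(G))\le|\Omega|+2\sum_{i=1}^L|g_i(V)| .
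\]
\end{lemma}
\begin{proof}
Let $K$ be the matrix whose entry is $1$ if $c=c'$ and $0$ otherwise. We claim that
\begin{equation}\label{eq:identity}
I-A(G)=K-\sum_{i=1}^LB(g_i,i).
\end{equation}
On the diagonal both sides equal $1$. For $c\ne c'$ the claim follows from the disjointness of the sets $E_i$. For $c=c'$ and $x\neq y$, condition \eqref{eq:prefix} shows that $B(g_i,i)$ equals $1$ for exactly one $i$, namely the first position where $x$ and $y$ differ. Both sides then vanish. It remains to use $\rk K=|\Omega|$ and \eqref{eq:B}.
\end{proof}

We therefore need maps $g_i$ that take few values and create no triangles.

\section{Storage codes on coset graphs}\label{sec:coset}
Let $S$ be a set of nonzero vectors that spans $\F_2^r$. The Cayley graph $\Cay(\F_2^r,S)$ is the coset graph of the binary code of length $n=|S|$ whose parity-check matrix has the elements of $S$ as its columns. It is $n$-regular, and it is triangle-free if and only if no three elements of $S$ add to zero.

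\subsection{A family of redundancy $3N^{2/3}$}
Let $\ell\ge2$ and $F=\F_{2^\ell}$. Choose distinct elements $\gamma_1,\dots,\gamma_\ell\in F$, and for each $i$ choose an $\F_2$-subspace $W_i$ of the line $\{(a,\gamma_ia):a\in F\}\subset F^2$. Then $W_i\cap W_j=\{0\}$ for $i\ne j$. For nonzero $x\in\F_2^\ell$ let $\nu(x)$ be the position of its first nonzero coordinate. Put
\begin{equation}\label{eq:S}
S=\{(c,x):\ x\ne0,\ c\in W_{\nu(x)}\setminus\{0\}\}\subset F^2\times\F_2^\ell\cong\F_2^{3\ell}.
\end{equation}

\begin{theorem}\label{thm:coset}
For every $\ell\ge2$ the following hold.

{\rm(a)} There is a connected triangle-free coset graph on $N=2^{3\ell}$ vertices with $\rk(I-A)<3N^{2/3}$. Its binary full-parity code has rate greater than $1-3N^{-1/3}$.

{\rm(b)} There is a connected triangle-free coset graph of degree $n=(\ell-1)2^\ell+1$ whose binary full-parity code has rate at least $1-(\log n)^2/n$.
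\end{theorem}
\begin{proof}
Suppose that three elements $(c,x),(c',y),(c'',z)$ of $S$ add to zero. Since $x+y+z=0$, the least of $\nu(x),\nu(y),\nu(z)$ is attained exactly twice, say $\nu(x)=\nu(y)=i<j=\nu(z)$. Then $c''=c+c'\in W_i\cap W_j=\{0\}$, a contradiction. So $\Cay(\F_2^{3\ell},S)$ is triangle-free.

Apply Lemma~\ref{lem:cancel} with $\Omega=F^2$, $L=\ell$, and $g_i(c,x)=(c+W_i,\,x_{<i})$. The set $E_i$ consists of the pairs whose difference $(c,x)$ lies in $S$ and has $\nu(x)=i$. These sets partition the edges of the Cayley graph. With $k_i=\dim W_i$ we have $|g_i(V)|=2^{2\ell-k_i+i-1}$, and therefore
\begin{equation}\label{eq:cosetrank}
\rk(I-A)\le 2^{2\ell}\Big(1+\sum_{i=1}^\ell2^{\,i-k_i}\Big).
\end{equation}

(a) Take $k_i=\ell$. The sum in \eqref{eq:cosetrank} is less than $2$. Sums of two generators with the same $x$ span $W_i\times\{0\}$ for each $i$, and $W_1+W_2=F^2$. Hence $S$ spans the whole space and the graph is connected.

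(b) Take $k_i=i$. The degree is $\sum_i2^{\ell-i}(2^i-1)=n$. By \eqref{eq:cosetrank}, the rate is at least $1-(\ell+1)2^{-\ell}$, and $(\ell+1)2^{-\ell}n\le\ell^2\le(\log n)^2$. The components of the graph are all isomorphic to the Cayley graph of the span of $S$, so passing to one of them preserves the rate.
\end{proof}

\begin{remark}
By \eqref{eq:alpha} and \eqref{eq:shearer}, the gap to rate $1$ in part (b) is within a factor $O(\log n)$ of the best possible for any storage code on any $n$-regular triangle-free graph. For $\ell=2$, part (b) gives the Clebsch graph. For $\ell=4$, the graph in part (a) has rank at most $736$ by \eqref{eq:cosetrank}. Its code has length $4096$ and rate above $0.82$, whereas the best numerical example in \cite{BZ} has length $65536$ and rate just below $0.82$.
\end{remark}

\subsection{A limit for abelian Cayley graphs}
The bound in Theorem~\ref{thm:coset}(a) holds over every field. Outside characteristic $2$ it is sharp up to the constant.

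\begin{theorem}\label{thm:limit}
Let $G$ be a triangle-free Cayley graph of an abelian group $\cG$ of order $N$. Let $d$ be the rank of $I+A$ or of $I-A$ over a field of characteristic other than $2$. Then $d^3+3Nd\ge N^2$, and so $d\ge(1-o(1))N^{2/3}$.
\end{theorem}
\begin{proof}
Let $M=I+\varepsilon A$ with $\varepsilon=\pm1$. In any triangle-free graph,
\begin{equation}\label{eq:cubic}
M_{uv}M_{vw}M_{wu}=(1-3\varepsilon)\,\delta_{uv}\delta_{vw}+\varepsilon\,(\delta_{uv}M_{vw}+\delta_{vw}M_{wu}+\delta_{wu}M_{uv}).
\end{equation}
Indeed, both sides are $1$ if $u=v=w$, they are $A_{vw}$ if $u=v\ne w$ (and symmetrically), and they are $0$ if $u,v,w$ are distinct.

Write $M_{uv}=f(v-u)$ and let $\delta$ be the indicator function of $0\in\cG$. Taking $(u,v,w)=(0,x,x+y)$ in \eqref{eq:cubic} gives
\[
(1-3\varepsilon)\,\delta(x)\delta(y)=f(x)f(y)f(x+y)-\varepsilon\big(\delta(x)f(y)+\delta(y)f(x)+\delta(x+y)f(x)\big).
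\]
For each term, consider the span of its translates as a function on $\cG\times\cG$. On the left this span has dimension $N^2$, because $1-3\varepsilon\in\{-2,4\}$ is nonzero. The translates of $f$ span a space of dimension $d$. Hence the first term on the right contributes at most $d^3$, and each of the other three at most $Nd$.
\end{proof}

\section{A family of storage codes of redundancy \texorpdfstring{$N^{1/2+o(1)}$}{N\^{}(1/2+o(1))}}\label{sec:main}
In this section we give up translation invariance and reach the optimal exponent. Let $R_q(N)$ be the maximum of $R_q(G)$ over triangle-free graphs on $N$ vertices.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. For every sufficiently large $N$ there are explicit triangle-free graphs $G^-$ and $G^+$ on $N$ vertices such that
\[
\rk(I-A(G^-)),\ \rk(I+A(G^+))\ \le\ \sqrt N\cdot2^{C\sqrt{\log N\log\log N}} .
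\]
Consequently, for every $q\ge2$,
\[
c_0\sqrt{\frac{\log N}N}\ \le\ 1-R_q(N)\ \le\ \frac{2^{C\sqrt{\log N\log\log N}}}{\sqrt N}.
\]
\end{theorem}

The idea is to apply Lemma~\ref{lem:cancel} with about $\sqrt N$ cliques of size about $\sqrt N$. We view $(c,x)$ as a point of a plane and let $g_i$ project it along the direction of slope $i$, using only the part of $x$ that precedes position $i$. A triangle then forces one point to be a convex combination of two others. This is excluded by recording a squared norm in $g_i$, as in Behrend's construction of progression-free sets \cite{Beh} and its use by Ruzsa and Szemer\'edi \cite{RS}. The graph $G^-$ suffices for storage codes, and $G^+$ is obtained from it by a second cancellation.

We need some notation. Let $m,h\ge1$ be integers and put
\[
b=2^h,\qquad L=mh,\qquad p=2L^2b,\qquad V=\Z_p^m\times\{0,1\}^L .
\]
Split $x\in\{0,1\}^L$ into $m$ consecutive blocks of $h$ bits. Reading each block as an integer gives a vector $\bar x\in\{0,\dots,b-1\}^m$. Position $i$ lies in block $t(i)=\lceil i/h\rceil$. Let $P_i$ be the diagonal $m\times m$ matrix with ones in the first $t(i)-1$ places and zeros elsewhere. Let $\beta_i(x)$ be the string of bits of block $t(i)$ that precede position $i$. It takes at most $b/2$ values, and
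\begin{equation}\label{eq:split}
x_{<i}=y_{<i}\iff P_i\bar x=P_i\bar y\ \text{ and }\ \beta_i(x)=\beta_i(y).
\end{equation}
A {\em slope} is a diagonal $m\times m$ matrix $\Lambda$ with entries in $\{0,1,\dots,2L^2\}$. It defines the map
\[
\varphi_\Lambda(c,x)=\big(c+\Lambda\bar x \bmod p,\ \ \bar x^\T\Lambda\bar x\big)\in\Z_p^m\times\Z .
\]
The second component lies between $0$ and $2L^2m(b-1)^2$, so $\varphi_\Lambda$ takes at most $2L^3b^2p^m$ values.

\begin{lemma}\label{lem:convex}
Let $\kappa$ range over a totally ordered set of colors. For each color, let $\Lambda_\kappa$ be a slope, $\Pi_\kappa$ a diagonal zero-one matrix, and $E_\kappa$ the edge set of a bipartite graph on $V$. Assume that
\begin{enumerate}
\item[(i)] for $\kappa<\kappa'$, the diagonal of $\Lambda_{\kappa'}-\Lambda_\kappa$ is nonnegative, and it is positive wherever $\Pi_\kappa$ or $\Pi_{\kappa'}$ is nonzero;
\item[(ii)] every edge $\{(c,x),(c',y)\}\in E_\kappa$ satisfies $\varphi_{\Lambda_\kappa}(c,x)=\varphi_{\Lambda_\kappa}(c',y)$ and $\Pi_\kappa\bar x\ne\Pi_\kappa\bar y$.
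\end{enumerate}
Then the sets $E_\kappa$ are pairwise disjoint and their union is triangle-free.
\end{lemma}
\begin{proof}
If an edge has two colors $\kappa<\kappa'$, then $(\Lambda_{\kappa'}-\Lambda_\kappa)(\bar x-\bar y)\equiv0\pmod p$. The entries of this vector are less than $p$ in absolute value, so it is zero. By (i) we get $\Pi_\kappa\bar x=\Pi_\kappa\bar y$, contrary to (ii).

Now suppose there is a triangle. Name its vertices $u=(c,x)$, $v=(c',y)$, $w=(c'',z)$ so that the edges $uv$, $vw$, $wu$ have colors $\kappa_1\le\kappa_2\le\kappa_3$. Put $D_1=\Lambda_{\kappa_2}-\Lambda_{\kappa_1}$ and $D_2=\Lambda_{\kappa_3}-\Lambda_{\kappa_2}$. Adding the three equalities in (ii) around the triangle eliminates $c,c',c''$ and gives
\begin{align}
D_1(\bar y-\bar x)+D_2(\bar z-\bar x)&\equiv0\pmod p,\label{eq:lin}\\
\bar y^\T D_1\bar y+\bar z^\T D_2\bar z-\bar x^\T(D_1+D_2)\bar x&=0.\label{eq:quad}
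\end{align}
The matrices $D_1,D_2$ are nonnegative and the entries of $D_1+D_2$ are at most $2L^2$. So the entries on the left of \eqref{eq:lin} are at most $2L^2(b-1)<p$ in absolute value, and \eqref{eq:lin} is an equality over $\Z$. Subtracting $2\bar x^\T$ times this equality from \eqref{eq:quad}, we obtain
\[
(\bar y-\bar x)^\T D_1(\bar y-\bar x)+(\bar z-\bar x)^\T D_2(\bar z-\bar x)=0 .
\]
Hence $D_1(\bar y-\bar x)=0$ and $D_2(\bar z-\bar x)=0$. If $\kappa_1<\kappa_2$, then (i) gives $\Pi_{\kappa_1}\bar x=\Pi_{\kappa_1}\bar y$. If $\kappa_2<\kappa_3$, then it gives $\Pi_{\kappa_3}\bar x=\Pi_{\kappa_3}\bar z$. Both conclusions contradict (ii). So the three colors are equal, which is impossible because $E_{\kappa_1}$ is bipartite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first construct graphs $\Gamma^-$ and $\Gamma^+$ on all of $V$.

{\em The graph $\Gamma^-$.} For $i\in[L]$ put
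\[
\Lambda_i=iL\,P_i,\qquad g_i(c,x)=\big(\varphi_{\Lambda_i}(c,x),\ \beta_i(x)\big).
\]
Suppose that $g_i(c,x)=g_i(c',y)$. Then $c'-c\equiv iL\,P_i(\bar x-\bar y)\pmod p$, and since $iL(b-1)<p$,
\begin{equation}\label{eq:cc}
c=c'\iff P_i\bar x=P_i\bar y .
\end{equation}
Together with \eqref{eq:split}, this shows that the maps $g_i$ satisfy \eqref{eq:prefix}. Define the sets $E_i$ as in Lemma~\ref{lem:cancel}, and let $\Gamma^-$ have edge set $\bigcup_iE_i$.

We apply Lemma~\ref{lem:convex} with colors $i\in[L]$ and $\Pi_i=P_i$. The bit $x_i$ is a bipartition of $E_i$, and (ii) follows from \eqref{eq:cc}. For $i<i'$, the diagonal of $\Lambda_{i'}-\Lambda_i$ is positive in the first $t(i')-1$ places and zero elsewhere, which gives (i). So the sets $E_i$ are disjoint and $\Gamma^-$ is triangle-free. Each $g_i$ takes at most $L^3b^3p^m$ values, and Lemma~\ref{lem:cancel} yields
\begin{equation}\label{eq:minus}
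\rk(I-A(\Gamma^-))\le p^m+2L^4b^3p^m\le3L^4b^3p^m .
\end{equation}

{\em The graph $\Gamma^+$.} The colors are now the pairs $(i,j)\in[L]^2$ with $t(j)<t(i)$, ordered lexicographically. In particular $j<L$. Put
\[
\Lambda_{ij}=\Lambda_i+jP_j,\qquad g_{ij}(c,x)=\big(\varphi_{\Lambda_{ij}}(c,x),\ \beta_i(x),\ \beta_j(x),\ x_i+x_j\bmod2\big).
\]
Let $E_{ij}$ be the set of pairs $\{(c,x),(c',y)\}$ with $P_j\bar x\ne P_j\bar y$ at which $B(g_{ij},i)$ equals $1$. Let $\Gamma^+$ have edge set $\bigcup E_{ij}$.

We apply Lemma~\ref{lem:convex} with $\Pi_{ij}=P_j$. Again $x_i$ is a bipartition, and (ii) holds by definition. To check (i), let $(i,j)<(i',j')$. If $i=i'$, the difference of the slopes is $j'P_{j'}-jP_j$, which is positive in the first $t(j')-1$ places and zero elsewhere. If $i<i'$, the difference is at least $i'L-iL-j>0$ in the first $t(i')-1$ places and zero elsewhere, and $t(j),t(j')<t(i')$. So the sets $E_{ij}$ are disjoint and $\Gamma^+$ is triangle-free.

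It remains to identify the entries $1$ of $B(g_{ij},i)$ with $P_j\bar x=P_j\bar y$. For such a pair, equality of the values of $\varphi_{\Lambda_{ij}}$ is equivalent to equality of the values of $\varphi_{\Lambda_i}$. By \eqref{eq:split}, these entries are therefore exactly the pairs with
\[
g_i(c,x)=g_i(c',y),\qquad x_i\ne y_i,\qquad x_{<j}=y_{<j},\qquad x_j\ne y_j .
\]
Since $t(j)<t(i)$, relation \eqref{eq:cc} shows that they are the edges in $E_i$ for which $x$ and $y$ first differ in position $j$. Conversely, by \eqref{eq:cc}, for every edge in $E_i$ the first difference occurs in a position $j$ with $t(j)<t(i)$. Summing over the colors gives $\sum B(g_{ij},i)=A(\Gamma^+)+A(\Gamma^-)$, that is,
\[
I+A(\Gamma^+)=I-A(\Gamma^-)+\sum_{(i,j)}B(g_{ij},i).
\]
There are at most $L^2/2$ colors, and each $g_{ij}$ takes at most $L^3b^4p^m$ values. By \eqref{eq:B} and \eqref{eq:minus},
\begin{equation}\label{eq:plus}
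\rk(I+A(\Gamma^+))\le4L^5b^4p^m .
\end{equation}

{\em Choice of the parameters.} Given $N$, take
\[
h=\big\lceil\sqrt{\log N\log\log N}\,\big\rceil,\qquad m=\Big\lceil\frac{\log N}{2h}\Big\rceil .
\]
Then $\sqrt N\le b^m\le b\sqrt N$, so $|V|=p^mb^m\ge N$. Let $G^\pm$ be the subgraph of $\Gamma^\pm$ induced by the first $N$ vertices in lexicographic order. Passing to a principal submatrix does not increase the rank. By \eqref{eq:minus} and \eqref{eq:plus}, both ranks in the theorem are at most
\[
4L^5b^4(2L^2)^mb^m\le 4L^5b^5(2L^2)^m\sqrt N .
\]
Since $L=O(\log N)$, the logarithm of the coefficient of $\sqrt N$ is
\[
O(h+m\log\log N)=O\big(\sqrt{\log N\log\log N}\big).
\]
The bounds on $R_q(N)$ now follow from \eqref{eq:rank}, \eqref{eq:alpha}, and \eqref{eq:shearer}.
\end{proof}

\begin{remark}
Adjacency in $G^\pm$ can be decided in time polynomial in $\log N$. If a connected graph is required, the components can be joined by bridges. This creates no triangles, and the code remains a storage code.
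\end{remark}

\section{Storage codes on graphs of large girth}\label{sec:girth}
The graphs above contain many $4$-cycles, as does every coset graph of degree at least $2$. For matrices with nonzero diagonal over the reals, sublinear rank forces $4$-cycles \cite{CPR,Pud}. Over $\F_2$ it forces no short cycles at all.

\begin{theorem}\label{thm:girth}
For every $g\ge3$ there exist $\eta>0$ and graphs with arbitrarily many vertices $N$ that have no cycle of length at most $g$, and whose binary full-parity codes have rate at least $1-6N^{-\eta}$.
\end{theorem}

We again cancel the edges of a union of cliques, with the vertices arranged in layers as in \cite{LWZ}. The all-one blocks are replaced by incidence matrices of points and lines, which are sparse and still have small binary rank. The next lemma is the rank estimate behind the lifted codes of Guo, Kopparty, and Sudan \cite{GKS}. We include its short proof.

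\begin{lemma}\label{lem:lines}
For every $m\ge2$ there is $\theta\in(0,1)$ such that, for infinitely many powers $q$ of $2$, the indicator vectors of all affine lines in $\F_q^m$ span a binary space of dimension at most $q^{m-2\theta}$.
\end{lemma}
\begin{proof}
Fix $a$ with $2^a\ge2m$ and let $q=2^{a\tau}$. The dimension may be computed over $\F_q$. The monomials $\prod_ix_i^{e_i}$ with $0\le e_i<q$ form a basis of the functions on $\F_q^m$. Divide the $a\tau$ binary digit positions into $\tau$ consecutive blocks, and call a monomial {\em good} if on some block the digits of all the $e_i$ are zero.

We claim that a good monomial sums to zero on every line. By Lucas' theorem, its restriction to a line with parameter $z$ is a combination of powers $z^k$ with $k=\sum_i k_i$, where the nonzero digits of $k_i$ are among those of $e_i$. The sum of $z^k$ over $\F_q$ vanishes unless $k$ is a positive multiple of $q-1$. Multiplication by $2$ modulo $q-1$ rotates the digits. Rotating the zero block to the top replaces each $k_i$ by an integer $k_i'<q/2^a$, which is zero only if $k_i$ is. If $k>0$, then $0<\sum_i k_i'<q/2\le q-1$, so $q-1$ does not divide $k$. This proves the claim.

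The dimension is thus at most the number of monomials that are not good. This number is $q^m(1-2^{-am})^\tau=q^{m-2\theta}$, where $\theta=-\frac1{2a}\log(1-2^{-am})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:girth}]
Let $m=2g+1$. Take $\theta$ and $q\ge g$ as in Lemma~\ref{lem:lines}, and put $s=\lceil q^\theta\rceil$, so that $2\le s\le q$. The vertex set is $[s]\times\F_q^m$, and we call the first coordinate the layer. For every $i<j$ and $x\in\F_q^m$, choose independently a uniformly random line $\lambda_{ij}(x)$ through $x$. Join $(i,x)$ to $(j,y)$ for all $y\in\lambda_{ij}(x)\setminus\{x\}$.

Over $\F_2$, the diagonal blocks of $I+A$ are identity matrices. For $i<j$ the block $(i,j)$ is $I+B_{ij}$, where the rows of $B_{ij}$ are indicator vectors of lines, and the block $(j,i)$ is its transpose. The matrix all of whose blocks are $I$ has rank $q^m$. Therefore the binary rank of $I+A$ is at most $q^m+s^2q^{m-2\theta}$.

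Next we count cycles of length $k$. Fix the layers of the $k$ vertices, in at most $s^k$ ways. Two edges of the cycle come from the same random line only if they meet at a vertex whose two neighbors on the cycle lie in one and the same higher layer. Call such a vertex {\em double}, and let $w$ be the number of double vertices. No two of them are consecutive.

There are at most $q^{m(k-w)}$ choices of points for the other vertices. The point of a double vertex must be collinear with the two distinct points of its neighbors, which leaves at most $q$ choices. The cycle is present only if $k-w$ independent lines take prescribed values, and each does so with probability $(q-1)/(q^m-1)\le q^{1-m}$. So the expected number of $k$-cycles is at most
\[
s^k\,q^{m(k-w)}\,q^w\,q^{(1-m)(k-w)}=(sq)^k .
\]

For some choice of the lines there are therefore at most $gq^{2g}\le q^m$ cycles of length at most $g$. Delete one vertex from each. The remaining graph has $N$ vertices with $sq^m/2\le N\le q^{m+1}$, and the rank has not increased. The rank divided by $N$ is at most
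\[
2(s^{-1}+sq^{-2\theta})\le6q^{-\theta}\le6N^{-\theta/(m+1)}. \qedhere
\]
\end{proof}

\section{Discussion}\label{sec:discussion}

\subsection{Ramsey graphs and nearly orthogonal sets}
Theorem~\ref{thm:main} has several consequences outside of coding theory.

\begin{corollary}\label{cor}
{\rm(a)} There are explicit triangle-free graphs on $N$ vertices with independence number $N^{1/2+o(1)}$. This is a constructive proof that $R(3,t)\ge t^{2-o(1)}$.

{\rm(b)} Over every field, the least rank of $I+A(G)$ for a triangle-free graph $G$ on $N$ vertices is $N^{1/2+o(1)}$.

{\rm(c)} For every finite field $\F$, there is a set of $d^{2-o(1)}$ non-self-orthogonal vectors in $\F^d$ in which every three vectors include an orthogonal pair.
\end{corollary}
\begin{proof}
An independent set indexes an identity submatrix of $I\pm A$. So (a) and (b) follow from Theorem~\ref{thm:main} and \eqref{eq:shearer}.

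For (c), use $uv^\T+vu^\T=(u+v)(u+v)^\T-uu^\T-vv^\T$ in \eqref{eq:identity}. This writes $I-A(G^-)$ as a sum of $N^{1/2+o(1)}$ matrices $\pm zz^\T$. In a finite field $-1$ is a sum of two squares, so all the signs can be made positive by at most doubling the number of terms. Thus $I-A(G^-)$ is the Gram matrix of $N$ vectors in dimension $N^{1/2+o(1)}$. No vector occurs three times, since $G^-$ is triangle-free.
\end{proof}

To our knowledge, the best previous explicit bound in (a) was $R(3,t)=\Omega(t^{3/2})$, due to Alon \cite{Alon}. Part (b) determines the exponent in the triangle-free Rank--Ramsey problem of \cite{BLS,LWZ}. The exponent in (c) is optimal because $R(3,d+1)=O(d^2)$; see \cite{CH} for background on this problem.

\subsection{Open problems}\hspace{1cm}

1. {\em The lower-order factor:} Is the least redundancy on triangle-free graphs of order $\sqrt{N\log N}$, or at least within a power of $\log N$ of it? We have neither proved nor disproved this.

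For full-parity codes in odd characteristic, a positive answer would have a consequence for matrix multiplication. Write $M=I+\varepsilon A=UW^\T$, where $U$ and $W$ have $d=\rk M$ columns over the field in question, and put $X_a=W^\T\diag(a)U$. By \eqref{eq:cubic},
\[
\tr(X_aX_bX_c)=(1-3\varepsilon)\sum_va_vb_vc_v\qquad\text{for }a,b,c\in\ker M .
\]
Let $J$ be an information set of $\ker M$, and let $J'\subset J$ be an information set of the subcode supported on $J$. Take $a$ in that subcode, and take $b,c$ vanishing on $J\setminus J'$. This restricts the $d\times d$ matrix multiplication tensor to a diagonal tensor of size $|J'|\ge N-2d$. The best lower bounds we know for the size of such a restriction also rely on Behrend's sets, and they lose more than any power of $\log d$ against $d^2$.

2. {\em Binary coset graphs:} The proof of Theorem~\ref{thm:limit} breaks down in characteristic $2$. The optimal exponent of the redundancy of binary full-parity codes on triangle-free coset graphs lies between $1/2$ and $2/3$. What is its value?

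3. {\em Large girth:} The constant $\eta$ in Theorem~\ref{thm:girth} is very small, and the construction is not explicit. The optimal exponent is unknown even for graphs without cycles of length $3$ and $4$.

\end{document}
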